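\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}

\begin{document}

\title[Einstein--Yang--Mills black hole interiors]{Oscillating singularities inside Einstein--Yang--Mills black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the interior of static, spherically symmetric black holes of the $SU(2)$ Einstein--Yang--Mills equations. In 1997, Donets, Gal'tsov and Zotov predicted that a generic interior has no Cauchy horizon and passes through infinitely many cycles of mass inflation. We prove this prediction. We classify all interiors into four types, and show that the horizon data of the three non-oscillating types form a nowhere dense set of measure zero. In the oscillating case the successive masses satisfy $M_{n+1}\ge\exp(M_n^{2-o(1)})$. Every sufficiently large colored black hole oscillates, whatever its number of nodes. The proof treats the interior as a competitive Liouville system whose two components bubble in turn, as in the shooting argument of Chen and Lin for Chern--Simons vortices.
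\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the system
\begin{equation}\label{eym}
\begin{cases}
r\mu_r=1-\mu-2\mu w_r^2-V^2/r^2,\\
r^2\mu w_{rr}+\big(r(1-\mu)-V^2/r\big)w_r+wV=0,\\
rS_r=2Sw_r^2,
\end{cases}\qquad V:=1-w^2 .
\end{equation}
These are the Einstein--Yang--Mills equations for a purely magnetic $SU(2)$ connection with amplitude $w(r)$ and the metric
$$g=-S^2\mu\,dt^2+\mu^{-1}dr^2+r^2d\Omega^2,\qquad \mu=1-\frac{2m(r)}r,\quad S>0.$$
For each pair $(r_h,w_h)$ in
$$\cD:=\{(r_h,w_h)\;|\;r_h>|1-w_h^2|\}$$
there is a solution, analytic near $r_h$, with $\mu(r_h)=0$ and $w(r_h)=w_h$; see \cite{BFM}. It is unique up to a constant factor in $S$, and $r=r_h$ is a nondegenerate event horizon. Its \emph{interior} is its restriction to the largest interval $(r_-,r_h)$, $r_-\ge0$, on which it exists with $\mu<0$. The case $w\equiv\pm1$ is the Schwarzschild solution. The case $w\equiv0$ is the magnetic Reissner--Nordstr\"om solution, whose interior ends at a Cauchy horizon.

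A solution is a \emph{colored black hole} if it exists for all $r>r_h$ with $\mu>0$ and $m$ bounded, and $w$ is not constant but tends to $\pm1$ at infinity. Such solutions were found numerically in \cite{VG1,Bi,KM}, and they are the classical counterexamples to the no-hair conjecture. See the survey \cite{VG2}.

\subsection{Main results}
We first list all possible interiors.

\begin{theorem}\label{th1}
Let $(r_h,w_h)\in\cD$. Then exactly one of the following holds as $r\downarrow r_-$.
\begin{itemize}
\item[(S)] $r_-=0$, $m$ has a finite positive limit, and $w=\pm1+O(r^2)$.
\item[(C)] $r_->0$, and the solution extends analytically across $r_-$, where $\mu$ has a simple zero (a Cauchy horizon).
\item[(P)] $r_-=0$, $w\to w_0\ne\pm1$, $w_r^2\to1$ and $r^2\mu\to-(1-w_0^2)^2$.
\item[(O)] $r_-=0$, $\limsup r^2\mu=0$ and $\liminf r^2\mu=-\infty$. The critical points of $g_{tt}$ near $0$ form a sequence $r_1>r_1^*>r_2>r_2^*>\cdots\to0$ of maxima $r_n$ and minima $r_n^*$, and the masses $M_n:=m(r_n^*)$ satisfy
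\begin{equation}\label{tower}
\frac{\log M_n}{\log(1/r_n^*)}\to\infty,\qquad M_{n+1}\ge\exp\big(M_n^{2-o(1)}\big).
\end{equation}
\end{itemize}
Call an interior of type {\rm(O)} \emph{nondegenerate} if $V$ and $S\mu w_r$ have finite nonzero limits. In that case $M_{n+1}=\exp\big(M_n^{2+o(1)}\big)$.
\end{theorem}

Let $\cE\subset\cD$ be the set of data that are not of type (O), and put $\cD_0:=\cD\cap\{w_h\neq\pm1\}$.

\begin{theorem}\label{th2}
The set $\cE$ is nowhere dense and has Lebesgue measure zero. Near each of its points it is a real-analytic set. If $\gamma$ is a real-analytic map of an open interval into $\cD_0$ whose image is not contained in $\cE$, then every point of $\gamma^{-1}(\cE)$ is isolated.
\end{theorem}

Colored black holes are expected to occupy only curves in $\cD$, so they need a separate statement.

\begin{theorem}\label{th3}
There is $R>0$ such that every colored black hole with $r_h\ge R$ has a nondegenerate interior of type {\rm(O)}. Consequently, in any real-analytic one-parameter family of colored black holes that has a member with $r_h\ge R$, the types {\rm(S), (C), (P)} occur only at isolated parameter values.
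\end{theorem}

\subsection{Earlier work and remarks}
The basic rigorous facts on colored black holes are as follows.

\medskip
\noindent{\bf Theorem A.} \cite{SWY,BFM,SW} {\it For every $r_h>0$ and $n\ge1$ there is a colored black hole for which $w$ has exactly $n$ zeros in $(r_h,\infty)$. Every colored black hole extends to all $r>0$.}
\medskip

Theorem A does not describe the singularity. Donets, Gal'tsov and Zotov \cite{DGZ} and Breitenlohner, Lavrelashvili and Maison \cite{BLM} gave local series solutions of the types (S), (C) and (P); see also \cite{Z}. Their numerical integration from the horizon produced violent oscillations unless the data were specially tuned. They explained these by freezing $w$ and dropping further terms, which leaves a planar system, and derived the growth from cycle to cycle in that approximation. This led to the following.

\medskip
\noindent{\bf Conjecture.} {\it A generic interior oscillates infinitely often as $r\to0$. Along the branches of colored black holes, other interiors occur only for discrete values of $r_h$.}
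\medskip

Theorems \ref{th1} and \ref{th2} prove the first assertion. Theorem \ref{th3} proves the second for every analytic branch that reaches large radius. As far as we know, it had not been proved that even one colored black hole oscillates, nor that the four types are exhaustive. For rigorous work on interiors with scalar hair, see \cite{V,LV}.

\begin{remark}
Our approach comes from Chen and Lin \cite{CL}, who extended an argument of Choe, Kim and Lin \cite{CKL}. They follow a shooting solution of a perturbed competitive Liouville system through three bubbles. The bubbles lie at separated scales and each is carried by one component. The slopes are passed from one to the next by the Pohozaev identity and by almost monotone linear combinations.

The interior problem has the same structure. Let $e_1=e^{u_1}$ and $e_2=e^{u_2}$ be the two Yang--Mills energy densities in \eqref{var} below. Up to perturbation terms,
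$$\begin{pmatrix}u_1''\\u_2''\end{pmatrix}+\begin{pmatrix}2&-2\\-2&0\end{pmatrix}\begin{pmatrix}e^{u_1}\\e^{u_2}\end{pmatrix}=0,$$
and the Pohozaev identity is the Hamiltonian constraint. Here the determinant is negative, and the alternation need not stop. The main new difficulty is that $w$ cannot be frozen: it may move far in one cycle, and either density may vanish. We handle this with the quantity $\Psi$ of Lemma \ref{psi} and by counting the zeros of $V$. The time coordinate is the usual one for cosmological singularities \cite{DHN}, and the functions $h/\si$ and $H$ below are versions of quantities used for the exterior in \cite{BFM}.
\end{remark}

\begin{remark}
The curvature operator of $g$ is diagonal, so the Kretschmann scalar is at least $16m^2/r^6$. Since $2m>r$ in the interior, it blows up for the types (S), (P) and (O). By \eqref{tower}, for type (O) it is not bounded by any power of $1/r$.
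\end{remark}

\begin{remark}
Numerically, the colored black holes with $n$ zeros form one branch (up to $w\mapsto-w$) parametrized by $r_h\in(0,\infty)$. We do not prove this statement about the exterior, and Theorem \ref{th3} says nothing about hypothetical branches confined to $r_h<R$. We also do not claim that almost every interior of type (O) is nondegenerate.
\end{remark}

Section 2 contains the proofs of all three theorems.

\section{Shooting from the event horizon}

We shall use the following standard theorem.

\medskip
\noindent{\bf Theorem B.} {\it Let $\mathcal M$ be an analytic manifold of equilibria of a real-analytic vector field. Suppose that the linearization at $x_0\in\mathcal M$ has exactly $\dim\mathcal M$ eigenvalues on the imaginary axis, counted with multiplicity. Then the local strong stable manifolds of the points of $\mathcal M$ near $x_0$ are analytic and depend analytically on the base point. Their union is an analytic submanifold $\mathcal W$ of a neighborhood of $x_0$, and every forward orbit that stays close enough to $x_0$ lies in $\mathcal W$.}
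\medskip

See \cite{F} for the smooth version. Analyticity follows from the analytic implicit function theorem, applied to the Lyapunov--Perron equation in a space of exponentially decaying functions.

Put $U=w_r$ and $\Phi=r(1-\mu)-V^2/r$. Solutions of \eqref{eym} give orbits of
\begin{equation}\label{hor}
\frac{d}{d\xi}(r,w,\mu,U)=\big(r^2\mu,\;r^2\mu U,\;\mu(\Phi-2r\mu U^2),\;-\Phi U-wV\big).
\end{equation}
The equilibria with $\mu=0$, $\Phi\ne0$ form a surface, and the nonzero eigenvalues are $\pm\Phi$. The invariant curve belonging to the eigenvalue $\Phi$ is an analytic graph over $r$, on which $\mu$ has a simple zero. For $\Phi>0$ it is the local solution of the introduction, which therefore depends analytically on the data. For $\Phi<0$ it is a solution crossing a Cauchy horizon.

In the interior define $\tau$ by $d\tau=dr/(S\mu r^2)$, write $'=d/d\tau$, and set
\begin{equation}\label{var}
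\begin{gathered}
a=S\sqrt{-\mu},\quad \si=ar,\quad k=-S\mu r,\quad h=-2\si'/\si,\quad p=S\mu w_r,\\
e_1=a^2V^2,\qquad e_2=2r^2p^2 .
\end{gathered}
\end{equation}
Then \eqref{eym} becomes
\begin{equation}\label{sys}
\begin{aligned}
r'&=-kr,& w'&=r^2p,& k'&=\si^2-e_1,\\
a'&=(k-\tfrac h2)a,\qquad& p'&=a^2wV,\qquad& h'&=2\si^2-2e_2,
\end{aligned}
\end{equation}
together with the constraint
\begin{equation}\label{poh}
k(h-k)=e_1+e_2-\si^2,
\end{equation}
which \eqref{sys} preserves. Conversely, $\mu=-k^2/\si^2$ and $S=a^2r/k$. The horizon is at $\tau=-\infty$. We take $S(r_h)=r_h/(r_h^2-V(r_h)^2)$, so that $h(-\infty)=-1$, and fix the origin of $\tau$ by $ke^{-\tau}\to1$. Then $e^\tau$ is an analytic coordinate near $r_h$, and the state at a fixed time is analytic in the data.

\begin{lemma}\label{glob}
The solution of \eqref{sys} exists on $\R$, with $k>0$ and $r\downarrow r_-$. The functions $k,h,\si,e_1,e_2,w'$ are bounded, and $\si^2,e_1,e_2$ are integrable. The limits $k_\infty,h_\infty$ at $+\infty$ exist, and $k_\infty(h_\infty-k_\infty)=0$.
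\end{lemma}

\begin{proof}
By \eqref{poh}, $k'=e_2-k(h-k)$. So $k$ stays positive and $S'/S=-e_2/k\le0$. Since $\si^2=Skr=-Sr'$, we get $\int\si^2\le S(r_h)r_h$. The equation for $k$ now shows that $k$ is bounded and $\int e_1<\infty$. Next, $h-k\ge-\si^2/k=-Sr$, so the equation for $h$ shows that $h$ is bounded and $\int e_2<\infty$. Thus $\si$, $e_1$, $e_2$ and $|w'|=r\sqrt{e_2/2}$ are bounded, and nothing blows up in finite time. Since $\tau$ is finite at every point of $(r_-,r_h)$, we have $r\downarrow r_-$. The last claim holds because $k'$, $h'$ and $k(h-k)$ are integrable.
\end{proof}

Set $\e=\si/h$ and $\theta=k+h/2$. We have
\begin{equation}\label{ray}
\theta'=\si^2-k(h-k).
\end{equation}

\begin{lemma}\label{late}
The ratio $h/\si$ is nondecreasing and tends to $+\infty$. At any time $\tau$ with $0<\e\le1$,
\begin{equation}\label{tail}
\int_\tau^\infty\si^2\le2\e\si,\qquad k\le h+\si,\qquad\int_\tau^\infty(e_1+e_2)\le7h.
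\end{equation}
\end{lemma}

\begin{proof}
From \eqref{sys}--\eqref{ray},
$$\si\Big(\frac h\si\Big)'=2\big(k-\tfrac h2\big)^2+2e_1,\qquad \si\Big(\frac\theta\si\Big)'=\si^2+\frac{\theta^2}4+\frac34\big(k-\tfrac h2\big)^2.$$
The first identity gives the monotonicity. The second gives $(\arctan\frac\theta{2\si})'\ge\si/2$, so $\int\si\le2\pi$. If $h/\si=2(1/\si)'$ were bounded above, then $\si\ge c/\tau$ for large $\tau$, a contradiction.

The first bound in \eqref{tail} follows from $\si^2=-2\e\si'$. The second follows from $(k-h/2)^2\le h^2/4+\si^2$. Finally, $\int_\tau^\infty(e_1+e_2)\le k+h/2+2\int_\tau^\infty\si^2\le7h$.
\end{proof}

\begin{lemma}\label{psi}
The function $\Psi:=pV/\sqrt{1+w^2}$ has a finite limit $\Psi_\infty$, and
\begin{equation}\label{psib}
|\Psi-\Psi_\infty|\le7h\quad\text{whenever }0<\e\le1.
\end{equation}
Moreover, $\Psi_\infty\ne0$ if and only if $p$ and $V$ have finite nonzero limits.
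\end{lemma}

\begin{proof}
We have
$$\Psi'=\frac w{\sqrt{1+w^2}}\,e_1-\frac{w(3+w^2)}{2(1+w^2)^{3/2}}\,e_2,$$
so $|\Psi'|\le e_1+e_2$, and \eqref{tail} applies. Also $|p'/p|\le e_1/|\Psi|$ and $|V'/V|\le e_2/|\Psi|$. These are integrable near $+\infty$ if $\Psi_\infty\neq0$. The converse is clear.
\end{proof}

Two further identities will be needed:
\begin{gather}
(pw)'=a^2w^2V+\tfrac12e_2,\label{pw}\\
Q'=V\big(\tfrac32e_2-e_1\big),\quad\text{where }Q:=k-\tfrac h2+pwV.\label{Q}
\end{gather}
We also use $b=\si/k$, $\zeta=aV/k$ and $U=-rp/k$. With a dot for $-r\,d/dr$,
\begin{equation}\label{five}
\begin{gathered}
\dot r=-r,\qquad\dot w=-rU,\qquad\dot b=\tfrac12b(\zeta^2-1-b^2-2U^2),\\
\dot\zeta=\tfrac12\zeta(\zeta^2+1-b^2-2U^2)+2bwU,\qquad\dot U=(\zeta^2-1-b^2)U-bw\zeta .
\end{gathered}
\end{equation}
For $b=0$ the second line is equivalent to the planar system of \cite{DGZ,BLM}. When $h>0$ we put $\ka=k/h$. Then
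\begin{equation}\label{kap}
1/\ka=1+\zeta^2+2U^2-b^2,\qquad b=\e/\ka .
\end{equation}

\subsection{The case $h_\infty>0$}
Here $k_\infty=h_\infty$ or $k_\infty=0$.

\begin{lemma}\label{SC}
If $k_\infty=h_\infty>0$, then {\rm(S)} holds. If $k_\infty=0<h_\infty$, then {\rm(C)} holds, $p\to0$ and $|V(r_-)|>r_-$; if also $w_h\ne0$, then $|w|\ge1$ somewhere in the interior. In both cases $\Psi_\infty=0$.
\end{lemma}

\begin{proof}
In the first case $r\to0$ and $a\to\infty$ exponentially. Since $e_1$ is bounded, $V\to0$, and $|w'|\le Cr$ gives $|V|\le Cr$. As $a^2r=Sk$ is bounded, we get in turn $|p|\le C\tau$, $|V|\le C\tau r^2$ and $|p'|\le C\tau r$. So $p$ converges and $V=O(r^2)$. Since $e_2/k$ is integrable near $+\infty$, $S$ has a positive limit, and so does $2m=r+k/S$.

In the second case $a$ decays exponentially, while $|w|\le C\tau$. Hence $k=\int_\tau^\infty a^2(V^2-r^2)$ decays exponentially, and $r_->0$. Also $p$ converges exponentially, with limit $0$ because $e_2$ is integrable. So $w$ converges. By l'H\^opital's rule,
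$$r/S=k/a^2\to(V(r_-)^2-r_-^2)/h_\infty,$$
and this limit is positive because $S\le S(r_h)$. Therefore $\mu=-k/(Sr)\to0$, and
\begin{equation}\label{Uform}
U=r\int_\tau^\infty a^2wV\Big/\int_\tau^\infty a^2(V^2-r^2)
\end{equation}
converges. The orbit thus tends to an equilibrium of \eqref{hor} with $\Phi<0$, and Theorem B gives (C). If $w_h\neq0$ and $|w|<1$ throughout, then $pw$ is strictly increasing by \eqref{pw}. This is impossible, since $pw$ vanishes at $\pm\infty$.
\end{proof}

\subsection{The case $h_\infty=0$}
Now $k_\infty=0$ as well. For large $\tau$, \eqref{ray} gives $\theta'\ge-2k\theta$, so $\theta/r^2$ is positive and nondecreasing. Hence $r\to0$.

We use the time $s=-2\log\si$, for which $ds=h\,d\tau$ and $s\to\infty$, and put $E_i=e_i/h^2$. Then
\begin{equation}\label{norm}
\begin{gathered}
\ka(1-\ka)=E_1+E_2-\e^2,\qquad\ka_s=2\ka E_2-E_1+(1-2\ka)\e^2,\\
(\log h)_s=2\e^2-2E_2,\qquad(\log r)_s=-\ka,\qquad(\log a)_s=\ka-\tfrac12,
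\end{gathered}
\end{equation}
and $0<\ka\le1+\e$. We first show that the two components separate.

\begin{lemma}\label{sep}
Either $E_1E_2\to0$, or {\rm(P)} holds with $\ka\to1/4$ and $\Psi_\infty\ne0$.
\end{lemma}

\begin{proof}
If $\Psi_\infty=0$, then \eqref{psib} and $\e|V|=r\sqrt{E_1}$ give
$$E_1E_2=2\e^2(1+w^2)\Psi^2/h^2\le98\big(2\e^2+\e r\sqrt{E_1}\big)\to0.$$
Let $\Psi_\infty\ne0$ and $\Lambda=\theta^3/(ar^2)$. By \eqref{ray},
$$(\log\Lambda)_s=\frac{12\e^2+(4\ka-1)^2}{4\ka+2}\ge0.$$
Lemma \ref{psi} gives $E_2\sqrt{E_1}=2p^2|V|ar^2/h^3\le C/\Lambda$, so we are done if $\Lambda\to\infty$. Otherwise $\int^\infty(4\ka-1)^2ds<\infty$, and $\ka\to1/4$ since $\ka_s$ is bounded. By \eqref{kap} and Lemma \ref{psi}, all variables in \eqref{five} are then bounded. So $\ka_{ss}$ is bounded and $\ka_s\to0$. Now \eqref{norm} yields $E_1\to1/16$ and $E_2\to1/8$, that is, $\zeta^2\to1$ and $U^2\to1$. Since $r^2\mu=-V^2/\zeta^2$, this is (P).
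\end{proof}

In Lemmas \ref{alt}--\ref{zeros} we assume that $h_\infty=0$ and $E_1E_2\to0$.

\begin{lemma}\label{alt}
The large solutions of $\ka(s)=1/2$ form a sequence $s_1<s_1^*<s_2<s_2^*<\cdots\to\infty$, with
$$\ka_s(s_n)<0<\ka_s(s_n^*),\qquad E_1(s_n)\to\tfrac14,\qquad E_2(s_n^*)\to\tfrac14 .$$
Also $\liminf\ka=0$ and $\limsup\ka=1$. If $\chi$ is the indicator function of $\{\ka>1/2\}$, then
\begin{equation}\label{sub}
\int^s|\ka-\chi|=o(s),\qquad h=e^{o(s)},\qquad\tau+|w|\le e^{o(s)}.
\end{equation}
\end{lemma}

\begin{proof}
{\it Step 1. The two bubbles.} Fix $\delta\in(0,1/2)$. Where $\delta\le\ka\le1-\delta$, the sum $E_1+E_2$ is bounded below. So on each late component of this set one of the $E_i$ is $o(1)$, and by continuity it is the same one throughout. Accordingly,
$$\ka_s=-\ka(1-\ka)+o(1)\qquad\text{or}\qquad\ka_s=2\ka^2(1-\ka)+o(1)$$
on that component. In the first case $E_1$ approaches a translate of the Liouville bubble $\frac14\operatorname{sech}^2(s/2)$. In both cases $\ka$ crosses $[\delta,1-\delta]$ monotonically, in time at most $C(\delta)$.

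For any $\delta'<\delta$, each sufficiently late crossing lies in its own crossing of $[\delta',1-\delta']$, whose length tends to infinity as $\delta'\to0$. Hence $\{s\,|\,\delta\le\ka\le1-\delta\}$ has density zero. This gives the first claim in \eqref{sub} and $\int^sE_2=o(s)$. The other two follow from \eqref{norm}, $d\tau=ds/h$ and $|w'|\le C$.

{\it Step 2. The alternation does not stop.} Suppose $\ka<1/2$ eventually. Then $a=e^{-s/2+o(s)}$, so $k\le\int_\tau^\infty e_1\le e^{-s+o(s)}$ and $\int^\infty k\,d\tau<\infty$. This contradicts $r\to0$.

Suppose $\ka>1/2$ eventually. Then $a=e^{s/2+o(s)}$ and $r=e^{-s+o(s)}$. From $|p'|=a|w|\sqrt{e_1}$ we get $|p|\le e^{s/2+o(s)}$. Hence $h\le2\int_\tau^\infty e_2\le e^{-s+o(s)}$, contrary to \eqref{sub}. So there are infinitely many crossings, and Step 1 gives the remaining claims.
\end{proof}

\begin{lemma}\label{grow}
We have $\limsup r^2\mu=0$ and
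$$\liminf_{n\to\infty}\frac{\log s_n^*}{s_n}\ge1,\qquad\liminf_{n\to\infty}\frac{s_{n+1}}{s_n^*}\ge2 .$$
If $\Psi_\infty\ne0$, these two quotients tend to $1$ and $2$.
\end{lemma}

\begin{proof}
Put $N=s_n$, and let a subscript $n$ denote the value at $s_n$. By \eqref{sub}, we may replace $\ka$ by $\chi$ when computing $\log a$ and $\log r$, with error $o(s)$. Also $\e^2=e^{-s+o(s)}$.

{\it Step 1. Just after $s_n$.} Since $E_1(s_n)\to1/4$, we have $a_n|V_n|=e^{o(N)}$. Since $\Psi$ is bounded, $|p_nV_n|\le e^{o(N)}$. Hence
\begin{equation}\label{an}
a_n\ge e^{-o(N)},\qquad|p_n|\le a_ne^{o(N)},\qquad a_nr_n=e^{-N/2}.
\end{equation}
On $[N,\min\{3N,s_n^*\}]$ we have $a=a_ne^{-(s-N)/2+o(N)}$ and $r\le r_n$. Integrating $|p'|=a|w|\sqrt{e_1}$ and then $|V'|=2r^2|wp|$, we obtain $|p|\le a_ne^{o(N)}$ and $a_n|V|\le e^{o(N)}$. Thus
$$E_2\le e^{-N+o(N)},\qquad E_1\le e^{-(s-N)+o(N)}.$$
In particular $s_n^*>3N$, and $\ka\le2(E_1+E_2)\le e^{-N+o(N)}$ on $[2N,3N]$. At $s=2N$ we find $r^2|\mu|=k^2/a^2\le e^{-N+o(N)}\to0$.

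{\it Step 2. Lower bounds.} By \eqref{norm}, $\ka_s\le2\ka^2+\e^2$. So $\hat\ka=\ka+\int_s^\infty\e^2ds$ satisfies $\hat\ka_s\le2\hat\ka^2$. It grows from at most $e^{-N+o(N)}$ at $3N$ to at least $1/2$ at $s_n^*$. Therefore $s_n^*\ge e^{N-o(N)}$. In particular $s_n=o(s_n^*)$, and so
\begin{equation}\label{star}
r(s_n^*)=e^{-o(s_n^*)},\qquad a(s_n^*)=e^{-s_n^*/2+o(s_n^*)}.
\end{equation}
It follows that
\begin{equation}\label{next}
\log a_{n+1}=\tfrac12s_{n+1}-s_n^*+o(s_{n+1}).
\end{equation}
With \eqref{an}, this gives the second lower bound.

{\it Step 3. Upper bounds.} Let $\Psi_\infty\neq0$, so that $p$ and $V$ have nonzero limits. Then $a_n=e^{o(s_n)}$, and \eqref{next} gives $s_{n+1}/s_n^*\to2$. On $[4N,s_n^*]$,
$$E_2=e^{-N+o(s)},\qquad E_1=e^{N-s+o(s)},$$
so $E_1+\e^2=o(E_2^2)$ there. By \eqref{norm}, $E_2=(1+o(1))\ka(1-\ka)$ and $\ka_s\ge\ka^2/2$ on this interval. Hence $s_n^*\le4N+2/\ka(4N)\le e^{N+o(N)}$.
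\end{proof}

The next lemma is needed only for Theorem \ref{th2}.

\begin{lemma}\label{zeros}
If $\Psi_\infty=0$, then $V$ has infinitely many zeros.
\end{lemma}

\begin{proof}
Suppose $V\neq0$ for large $\tau$. Note that $w\not\equiv0$, since $E_2(s_n^*)\to1/4$. If $V>0$, then $pw$ is strictly increasing by \eqref{pw}. If $V<0$, then $w$ and $p'$ have fixed signs. In both cases $pwV$ eventually has a fixed sign. Since $(V^2)'=-4r^2pwV$, either $|V|$ is eventually bounded below, or $V\to0$ and $pwV>0$.

In the first case \eqref{psib} gives $|p|\le Ch$. Then $E_2\le Cr^2\to0$, contrary to Lemma \ref{alt}. In the second case $Q\to0$, so $Q=o(h)$ by \eqref{Q} and \eqref{tail}. Then $\ka-\frac12<Q/h\to0$, again contrary to Lemma \ref{alt}.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{th1}]
The four types exclude each other. By Lemmas \ref{SC} and \ref{sep}, only the case $h_\infty=0$, $E_1E_2\to0$ remains. As $g_{tt}=a^2$, the maxima and minima of $g_{tt}$ are at $s_n$ and $s_n^*$. Since $2m=r+k^2/(a^2r)$, \eqref{star} gives $\log M_n=(1+o(1))s_n^*$. It also gives $r^2\mu\to-\infty$ along $s_n^*$, and the first part of \eqref{tower}. Everything else follows from Lemmas \ref{grow} and \ref{psi}.
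\end{proof}

Note that $\ka$ detects the type. It tends to $1$, $0$, $1/4$ for (S), (C), (P) respectively, and oscillates between $0$ and $1$ for (O). Also,
\begin{equation}\label{open}
\{\Psi_\infty\ne0\}\text{ is an open subset of }\cD.
\end{equation}
Indeed, on this set $h_\infty=0$ by Lemma \ref{SC}, so $|\Psi|>7h$ and $0<\e<1$ at some time. These are open conditions, and they imply $\Psi_\infty\neq0$.

\subsection{Solutions near an exceptional one}

\begin{lemma}\label{Pback}
Given $L>0$ and a neighborhood $\mathcal N$ of the four points $(\pm1,\pm1)$, there is $\e_0>0$ with the following property. Every interior of type {\rm(P)} has $(\zeta,U)\in\mathcal N$ and $\frac15\le\ka\le\frac13$ at all times when $0<\e\le\e_0$ and $r\le L$.
\end{lemma}

\begin{proof}
For $b=0$, the four points are sources of the planar system in \eqref{five}, with eigenvalues $(1\pm i\sqrt{15})/2$. So we may take $\mathcal N$ to be a union of four small ellipses, whose boundaries that field crosses strictly outward. On $\overline{\mathcal N}$ we have $b\le C\e$ by \eqref{kap}, and $b^2w^2\le b^2+br|\zeta|$. Thus, for small $\e_0$, the true solution also crosses $\partial\mathcal N$ only outward. The conditions on $\e$ and $r$ persist at later times, and a solution of type (P) ends in $\mathcal N$. So it was in $\mathcal N$ already, and \eqref{kap} gives the bound on $\ka$.
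\end{proof}

In the rest of the paper we consider sequences of interiors indexed by $j$. We suppress the index, and $o(1)$ refers to $j\to\infty$. The next lemma follows a solution through one bubble of the second component.

\begin{lemma}\label{infl}
Suppose that at some times $\tau_j$ we have $r\le C$, $a\to0$, $k\to0$ and $(w,p,h)\to(w_*,p_*,h_*)$, where $h_*>0$ and
$$d:=\big|\,|p_*w_*+h_*/4|-|p_*|\,\big|>0.$$
Then, for large $j$, the interior is either nondegenerate of type {\rm(O)} or of type {\rm(C)}. Along any subsequence of type {\rm(C)} we have $p_*=0$, and $(w,k,h,r/r(\tau_j))\to(w_*,0,h_*,1)$ uniformly on $[\tau_j,\infty)$.
\end{lemma}

\begin{proof}
At $\tau_j$ both $\e$ and $\ka$ tend to $0$, so Lemma \ref{Pback} excludes (P). By \eqref{tail}, $\int_{\tau_j}^\infty\si^2\to0$. Hence on $[\tau_j,\infty)$ we have $k=o(1)$, $h\le C$ and, by \eqref{poh}, $|w'|\le C$.

Fix $0<\delta<\min\{h_*,d/8\}$, and let $T_j\le\infty$ be the first time after $\tau_j$ at which $h=\delta$. On $[\tau_j,T_j)$ we have $a'\le-\delta a/4$, and so
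\begin{equation}\label{adec}
a^2(1+w^4)\le o(1)e^{-\delta(\tau-\tau_j)/4}.
\end{equation}
Since $p'=a^2wV$ and $(pw+h/4)'=a^2w^2V+\si^2/2$, both $p$ and $pw+h/4$ change by $o(1)$ there. If $T_j<\infty$, then at $T_j$
$$|\Psi|\ge\big|\,|pw|-|p|\,\big|\ge d-\delta/4-o(1)>7h.$$
So $\Psi_\infty\neq0$, and the interior is nondegenerate of type (O).

If $T_j=\infty$, then $h_\infty>k_\infty$ and the type is (C). Integrating from $+\infty$ and using \eqref{adec}, we get $|p|+k\le o(1)e^{-\delta(\tau-\tau_j)/4}$. The remaining claims follow from \eqref{sys}.
\end{proof}

Let $\mathcal Z$ denote the number of zeros of $V$ in the interior. For data in $\cD_0$ these zeros are simple, because $V=p=0$ forces $w\equiv\pm1$.

\begin{lemma}\label{local}
Every $x\in\cE$ has a neighborhood in which $\cE$ is a real-analytic set consisting of data of the same type as $x$. If $x\in\cD_0$ has type {\rm(S)} or {\rm(C)}, then $\mathcal Z$ is finite and constant on $\cE$ near $x$.
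\end{lemma}

\begin{proof}
In each case the orbit of $x$ tends to an equilibrium to which Theorem B applies. For (C) it is an equilibrium of \eqref{hor}. For (S) and (P) it lies on a line of equilibria of \eqref{five}, with $r=b=0$ and $w$ free. The transverse eigenvalues are $-1,-\frac12,\frac12,-1$ for (S), and $-1,-1,(1\pm i\sqrt{15})/2$ for (P).

Fix a large time $\tau_0$. Data whose state at $\tau_0$ lies in $\mathcal W$ have the same type as $x$, and they form an analytic set near $x$. So it suffices to show the following: if $x_j\in\cE$ and $x_j\to x$, then for large $j$ the orbit of $x_j$ stays close to the equilibrium for all $\tau\ge\tau_0$. Choose $\tau_j\to\infty$ so slowly that the solutions for $x_j$ and $x$ differ by $o(1)$ on $[\tau_0,\tau_j]$, in all our variables. Only $\tau\ge\tau_j$ remains to be considered.

{\bf Case 1.} $x$ has type (P). By \eqref{open}, so has $x_j$. Lemma \ref{Pback} controls $\zeta$, $U$ and $b=\e/\ka$, and then $|\dot w|\le Cr$ controls $w$.

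{\bf Case 2.} $x$ has type (C). Lemma \ref{infl} applies with $p_*=0$. So $x_j$ has type (C), and $(r,w,k,h)$ converges uniformly on $[\tau_j,\infty)$. Formula \eqref{Uform} then controls $U$. Also $k\le C\int_\tau^\infty a^2\le Ca^2$, so $|\mu|=k^2/\si^2\le Ck=o(1)$.

{\bf Case 3.} $x$ has type (S). Let $k_*$ be its value of $k_\infty$. At $\tau_j$ we have $r,\e,V,pV\to0$ and $k,h\to k_*$, so $Q\to k_*/2$. Lemma \ref{Pback} excludes (P), and hence $\Psi_\infty=0$ for $x_j$. By \eqref{tail}, on $[\tau_j,\infty)$ the functions $k,h$ are nonincreasing up to $o(1)$, and $k\le h+o(1)$. Moreover $e_1+e_2$ and its integral there are uniformly bounded.

Fix $\delta\in(0,k_*)$, and suppose that along a subsequence $k$ first reaches $k_*-\delta$ at some $T_j>\tau_j$. On $[\tau_j,T_j]$ we have $|w'|\le Cr\le-Cr'$, so $V=o(1)$. By \eqref{Q}, $Q=k_*/2+o(1)$, and therefore
\begin{equation}\label{kick}
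pwV\ge Q-k/2-o(1)\ge\delta/2-o(1)
\end{equation}
at $T_j$. In particular $|p(T_j)|\to\infty$. After $T_j$, as long as $pwV>0$, the function $|p|$ increases, and $|w'|=e_2/(2|p|)$ has integral $o(1)$. Thus $V=o(1)$ and \eqref{kick} persist for all later times. This contradicts $\Psi_\infty=0$.

Since $\delta$ is arbitrary, $k,h\to k_*$ and $V\to0$ uniformly on $[\tau_j,\infty)$. By \eqref{kap}, $b,\zeta,U\to0$ uniformly there.

\smallskip
For the claim on $\mathcal Z$, recall that the zeros of $V$ are simple and that $V(r_h)\ne0$. So it is enough to show that, for $\tau_0$ large, $V$ has no zero in $[\tau_0,\infty)$ for any data in $\cE$ near $x$. In Case 2 this follows from $|V(r_-)|>r_-$. In Case 3 we may assume $a'\ge k_*a/4$ and $\frac12\le|w|\le2$ on $[\tau_0,\infty)$. After a zero, $|V|$ would attain a maximum $\bar V>0$, at a time when $p=0$. From then on $|p|\le C\bar Va^2$, and so
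$$\bar V\le C\bar V\int_{\tau_0}^\infty\si^2.$$
By \eqref{tail}, this is false for large $\tau_0$.
\end{proof}

\subsection{Large horizon radius}
In the variable $\rho=r/r_h$, system \eqref{eym} is analytic in the parameter $r_h^{-2}$, including its value $0$. By Theorem B, so is the local solution at the horizon. Thus, if $r_h\to\infty$ and $w_h\to\om_h$, then $r_hS\to1$, $\mu\to\mu_0:=1-1/\rho$ and $w\to\om$, where
\begin{equation}\label{test}
(\mu_0\om_\rho)_\rho=-\rho^{-2}f(\om),\qquad\om(1)=\om_h,\qquad f(y):=y(1-y^2),
\end{equation}
and $\om$ is analytic at $\rho=1$. The convergence is in $C^1$ on compact subintervals of $(0,\infty)$ on which $\om$ exists.

\begin{lemma}\label{in}
Let $0\le\om_h<1$, or let $\om_h>1$ be sufficiently close to $1$. Then $\om$ exists on $(0,1]$ with bounded derivative, and $\om_0:=\om(0+)\in[0,1)$. We have $\om_0=0$ only if $\om\equiv0$, and $\om_0\to1$ as $\om_h\to1$.
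\end{lemma}

\begin{proof}
For $\rho<1$, integration of \eqref{test} gives
\begin{gather}
-\om_\rho=\frac\rho{1-\rho}\int_\rho^1\frac{f(\om(y))}{y^2}\,dy,\label{volt}\\
(1-\rho)\big(2(1-\om)+\rho\om_\rho\big)=\int_\rho^1(2+\om)(1-\om)^2dy.\label{idn}
\end{gather}
The right side of \eqref{volt} is an average of $f(\om)$. If $\om_h$ is near $1$, Gronwall's inequality therefore gives $|\om-1|\le C|\om_h-1|$. If $0<\om_h<1$, then $\om$ increases as $\rho$ decreases, and \eqref{idn} prevents it from reaching $1$. In both cases $\om_\rho$ is bounded, and letting $\rho\to0$ in \eqref{idn} gives $\om_0<1$.
\end{proof}

\begin{lemma}\label{large}
Let $\om_h$ be as in Lemma \ref{in}, with $\om_0\ne1/3$. If $r_h\to\infty$ and $0<w_h\to\om_h$, then the interior is eventually nondegenerate of type {\rm(O)}.
\end{lemma}

\begin{proof}
For fixed $\rho\in(0,1)$,
$$k\to1-\rho,\quad h\to1-2\rho,\quad\si^2\to\rho(1-\rho),\quad a\to0,\quad p/a^2\to-\om_\rho .$$
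So there are times $\tau_j$ at which $k,h\to1$, $\si,a\to0$, $w\to\om_0$ and $|p|\le Ca^2$. By \eqref{tail}, $\int_{\tau_j}^\infty\si^2\to0$. Hence $h\le1+o(1)$ and $e_1\le C$ after $\tau_j$.

Consider the maximal interval after $\tau_j$ on which $k>3/4$ and $|w-\om_0|<(1-\om_0)/2$. There $a=\sqrt{e_1}/V\le C$ and $a'\ge a/5$, so the interval ends at a finite time $T_j$. On it $|p|\le Ca^2$, and therefore $|w'|+e_2\le C\si^2$. Thus $w=\om_0+o(1)$, $h=1+o(1)$ and $k(T_j)=3/4$. Write $V_0=1-\om_0^2$. From $p'=(w/V)(\si^2-k')$ we get $p=(1-k)\om_0/V_0+o(1)$. At $T_j$, \eqref{poh} gives $a^2V_0^2\to3/16$, so $r=\si/a\to0$.

The state at $T_j$ thus converges to a point on the Liouville bubble
$$r=0,\quad w=\om_0,\quad h=1,\quad -k'=a^2V_0^2=k(1-k),\quad p=(1-k)\om_0/V_0,$$
which solves \eqref{sys}. Along it $k$ and $a$ tend to $0$. By continuous dependence, there are later times at which the hypotheses of Lemma \ref{infl} hold, with
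$$(w_*,p_*,h_*)=(\om_0,\om_0/V_0,1),\qquad d=\frac{|1-3\om_0|}{4(1+\om_0)}>0.$$
A subsequence of type (C) would force $\om\equiv0$ and $w\to0$ uniformly in the whole interior. Lemma \ref{SC} excludes this.
\end{proof}

It remains to show that colored black holes avoid the value $1/3$.

\begin{lemma}\label{third}
If $0<\om_h<1$ and $|\om|\le1$ on $[1,\infty)$, then $\om_0\ne1/3$.
\end{lemma}

\begin{proof}
Suppose $\om_0=1/3$. Put $v=-\om$ and $D=(\rho-1)v_\rho$. Then $\rho D_\rho=D-f(v)$. Since $v$ is bounded,
\begin{equation}\label{Db}
D=\rho\int_\rho^\infty\frac{f(v(y))}{y^2}\,dy,\qquad|D|\le\frac2{3\sqrt3}<0.385\qquad(\rho\ge1).
\end{equation}
We shall contradict this bound in four steps.

{\it Step 1. The value $\om_h$.} Replace $f(\om)$ by $\nu\om$ in \eqref{test}. The regular solution with value $1$ at $\rho=1$ is ${}_2F_1(\alpha,\beta;1;1-\rho)$, where $\alpha+\beta=-1$ and $\alpha\beta=\nu$. By Gauss's formula its value at $0$ is $\cosh(\pi\sqrt{\nu-1/4})/(\pi\nu)$. This is $2.428\ldots$ for $\nu=1$ and $2.220\ldots$ for $\nu=8/9$. On $(0,1]$ we have $\frac89\om\le f(\om)\le\om$, and the kernel in \eqref{volt} is positive. By comparison, $0.137<\om_h<0.151$.

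{\it Step 2. The first zero.} We use the explicit solution \cite{BCC}
$$\phi=\frac{\lambda-\rho}{\rho+3\lambda-3},\qquad\lambda=\frac{3+\sqrt3}2,\qquad\phi(1)=2-\sqrt3>\om_h,$$
of the equation in \eqref{test}. The Wronskian $G=\mu_0(\om_\rho\phi-\om\phi_\rho)$ satisfies
\begin{equation}\label{wr}
G(1)=0,\qquad G_\rho=\rho^{-2}\om\phi(\om^2-\phi^2).
\end{equation}
So $\om/\phi$ decreases from $\rho=1$ on, and $\om$ has a first zero $\rho_0<\lambda$. Since $\phi$ is convex, $\om\le\om_h(\lambda-\rho)/(\lambda-1)$ on $[1,\rho_0]$. On this interval \eqref{test} gives $|\om_\rho|\le\om_h$, so $\om\ge\om_h(2-\rho)$ and $\rho_0\ge2$. Hence $q:=(\mu_0v_\rho)(\rho_0)=\int_1^{\rho_0}\rho^{-2}f(\om)\,d\rho$ satisfies
$$0.041<(1-\log2)f(\om_h)\le q\le\Big(1-\frac{\log\lambda}{\lambda-1}\Big)\om_h<0.056.$$

{\it Step 3. The first maximum of $v$.} After $\rho_0$, while $v>0$, we have $\mu_0v_\rho\le q$. So $v\le qP$, where $P=\rho-2+\log(\rho-1)$. Since
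$$\int_2^8\rho^{-2}P\,d\rho=\tfrac78\log7-\tfrac34<1,$$
\eqref{test} shows that $v_\rho>0$ on $[\rho_0,8]$. Also $v(5)<0.25<|\phi(5)|$, whereas $\om/\phi\to+\infty$ as $\rho\downarrow\lambda$. So at some point of $(\lambda,5)$ we have $0<\om/\phi<1$ and $G<0$. By \eqref{wr}, the quotient keeps decreasing while $v>0$.

If $v$ were increasing forever, it would thus have a limit $v_\infty\in(0,1)$. Then $D\to f(v_\infty)>0$ by \eqref{Db}, which is impossible for bounded $v$. So $v$ has a first critical point $\rho_1>8$ after $\rho_0$, and $0<v(\rho_1)<1$.

{\it Step 4. Growth of $D$.} Where $D\ne0$,
$$\frac{dD}{dv}=\mu_0\Big(1-\frac{f(v)}D\Big).$$
Start at a zero of $v$ with $|D|=D_0>0$ and $\mu_0\ge\nu$; by symmetry let $D>0$. Then $D$ increases until the orbit meets the diagonal $v=D$, and $dD/dv\ge\nu(1-v/D_0)$ for $v\le D_0$. So
\begin{equation}\label{gain}
|D|\ge(1+\nu/2)D_0\quad\text{on the diagonal.}
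\end{equation}
At $\rho_0$ we have $D_0=\rho_0q>0.082$ and may take $\nu=1/2$. The diagonal is therefore met at $v>0.1025$.

We now compare with the equation $dD/dv=1-v/D$. Its orbits are the multiples of
$$(v,D)=e^{\psi/\sqrt3}\big(\sin\psi,\;\sin(\psi+\pi/3)\big).$$
The orbit through $(y,y)$ passes next through $(\Gamma y,0)$ and $(0,-\Gamma^2y)$, where $\Gamma=e^{\pi/(3\sqrt3)}>1.83$. In the sector $0<D\le v$ our solution satisfies $dD/dv\ge1-v/D$. Hence $v(\rho_1)>0.187$.

After $\rho_1$, $|D|$ increases while $v$ decreases to a second zero. Here $\mu_0>7/8$. So for $0<v\le0.187$,
$$-\frac{d|D|}{dv}\ge0.844\Big(1+\frac v{|D|}\Big),$$
and $\tilde D=|D|/0.844$ satisfies $-d\tilde D/dv\ge1+v/\tilde D$. By comparison, at the second zero $|D|\ge0.844\cdot1.83\cdot0.187>0.288$. Now \eqref{gain} with $\nu=7/8$ gives $|D|>0.41$ at a later point. This contradicts \eqref{Db}.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{th2}]
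Local analyticity is Lemma \ref{local}. The set $\cE\cap\cD_0$ is the union of the set $\mathcal P$ of data of type (P) and the sets $\cE_N$, $N\ge0$, of data in $\cD_0$ of type (S) or (C) with $\mathcal Z=N$. By Lemma \ref{local}, each of these sets is open in $\cE\cap\cD_0$ and analytic near each of its points. We claim that each is closed in $\cD_0$.

By Lemma \ref{Pback}, a limit of points of $\mathcal P$ has $\frac15\le\ka\le\frac13$ for large $\tau$, so it has type (P). Let $x\in\cD_0$ be a limit of points of $\cE_N$. Then $\Psi_\infty=0$ at $x$ by \eqref{open}, and $\mathcal Z\le N$ at $x$ because the zeros are simple. By Lemma \ref{zeros}, $x$ is not of type (O). Lemma \ref{local} then gives $x\in\cE_N$.

These sets are therefore closed analytic subsets of $\cD_0$. The preimage of each under $\gamma$ is a proper closed analytic subset of an interval, hence discrete. As each is open in $\cE\cap\cD_0$, the claim on $\gamma$ follows.

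The set $\cD_0$ has three components, given by $|w_h|<1$, $w_h>1$ and $w_h<-1$. Each contains data of type (O), by Lemma \ref{large} with $\om_h$ near $1$ and the symmetry $w\mapsto-w$. By analytic continuation, $\mathcal P$ and all the $\cE_N$ have measure zero, and hence so does $\cE$. Finally, $\cE$ is locally closed and has empty interior, so it is nowhere dense.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{th3}]
For a colored black hole, the second equation in \eqref{eym} shows that $|w|$ has no local maximum greater than $1$ in $[r_h,\infty)$. So $|w|\le1$ there, and $0<|w_h|<1$ because $w$ is not constant.

Suppose the first assertion fails along a sequence with $r_h\to\infty$. We may assume $0<w_h\to\om_h\in[0,1]$. If $\om_h<1$, then $|\om|\le1$ on $[1,\infty)$. By Lemma \ref{third}, $\om_0\neq1/3$ (this is trivial if $\om_h=0$), and Lemma \ref{large} gives a contradiction.

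It remains to exclude $\om_h=1$. In the exterior $m_r=\mu U^2+V^2/(2r^2)\ge0$, so $\Phi\ge r_h-1/r_h$. The equation $r^2\mu U_r=-\Phi U-wV$ then gives $|U|\le C/r_h$. Hence $r\mu_r=1-\mu+o(1)$ uniformly, and $\mu\ge1/3$ for $r\ge3r_h$. Since $m$ is bounded, it follows that $S$ is bounded. The function $H=2r^2\mu U^2-V^2$ satisfies
$$(SH)_r=2rSU^2(3\mu-1)\ge0\qquad\text{for }r\ge3r_h.$$
The regular solution of the linearization of \eqref{test} at $\om\equiv1$ is $\rho^2$. By analytic dependence, $(1-w)/(1-w_h)\to\rho^2$ in $C^1([1,3])$, and so
$$H/(1-w_h)^2\to4\rho^3(\rho-2).$$
Thus $H(3r_h)>0$ for large $j$, and $H$ has a positive lower bound on $[3r_h,\infty)$. Then so does $r|w_r|$, which contradicts $|w|\le1$.

This proves the first assertion. The second follows from Theorem \ref{th2}, since the data of colored black holes lie in $\cD_0$.
\end{proof}

\end{document}
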